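\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def\R{\mathbb R}
\def\proof{\noindent{\bf Proof }}
\def\proofbox{\mbox{\bf Q.E.D.}\medskip}

\begin{document}

\title{The densest packings by any number of equal spherical caps:
the $600$-cell and the crosspolytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

MSC2020 Subject class: 52C17

\begin{abstract}
We prove the conjecture of L. Fejes T\'oth from 1959 that the $120$ balls centered at the
vertices of the $600$-cell form the densest packing of $S^3$ by equal balls, whatever the
radius and the number (at least three) of the balls. The main step is the sharp dodecahedral
bound for Dirichlet-Voronoi cells in $S^3$. We also show that for $d\geq 300$, the regular
crosspolytope determines the densest packing of $S^{d-1}$ by at least $d$ equal balls.
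Both optima are unique and stable.
\end{abstract}

\section{Introduction}

The extremal properties of regular polytopes are a classical theme in the theory of packings
(see L. Fejes T\'oth \cite{FTL64,FTL72}). We write $\omega(\varphi)$ for the proportion of
$S^{d-1}$ covered by a spherical ball of radius $\varphi$, so a packing of $k$ such balls has
{\it density} $k\,\omega(\varphi)$. If a simplicial regular polytope $P$ inscribed into
$S^{d-1}$ has $k_P$ vertices and edge length $2\sin\varphi_P$, then the balls of radius
$\varphi_P$ around its vertices form a packing of density $\Delta_P=k_P\,\omega(\varphi_P)$.
The table lists these packings in $S^3$.
$$
\begin{array}{|l|c|c|c|}
\hline
\mbox{Polytope $P$ in $\R^4$}&k_P&\varphi_P&\Delta_P\\
\hline\hline
\mbox{simplex}&5&\frac12\arccos\frac{-1}4&0.68057\ldots\\[0.5ex]
\hline
\mbox{crosspolytope}&8&\frac{\pi}4&0.72676\ldots\\[0.5ex]
\hline
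\mbox{$600$-cell $Q$}&120&\frac{\pi}{10}&0.77412\ldots\\[0.5ex]
\hline
\end{array}
$$

When the number of balls is prescribed to be $k_P$, such a packing is optimal (see
R.A. Rankin \cite{Ran55} for simplices and crosspolytopes, L. Fejes T\'oth \cite{FTL72} for the
icosahedron, and K. B\"or\"oczky \cite{Bor78} for the $600$-cell). K. B\"or\"oczky,
K.J. B\"or\"oczky, A. Glazyrin and \'A. Kov\'acs \cite{BBGK} proved the following stronger
statement, whose case $\varepsilon=0$ is the classical uniqueness of the optimum.\\

\noindent{\bf Theorem A }{\it Every simplicial regular polytope $P$ inscribed into $S^{d-1}$,
$d\geq 3$, admits constants $\varepsilon_P,c_P>0$ with the following property. Given a packing
of $k_P$ balls of radius at least $\varphi_P-\varepsilon$ where $0\leq\varepsilon<\varepsilon_P$,
there is a $\Phi\in O(d)$ such that each center is within spherical distance $c_P\varepsilon$
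of a vertex of $\Phi P$.}\\

In this paper the number of balls is not prescribed, and we ask for the densest of all
packings of the sphere by equal balls. Very small numbers have to be excluded, as two
hemispheres have density one. On $S^2$ there is no densest packing: the density of three or
more caps is always less than the planar optimum $\pi/\sqrt{12}$, and it can be arbitrarily
close to this value (see \cite{FTL72}). The situation in $S^3$ is different because $\Delta_Q$
exceeds the optimal density $\pi/\sqrt{18}=0.74048\ldots$ in $\R^3$. In 1959,
L. Fejes T\'oth \cite{FTL59} conjectured that the $600$-cell gives the densest packing of
$S^3$ by at least four equal balls (see G. Fejes T\'oth \cite[Section~2.2]{FTG22}).

The best earlier bound that we know of is $0.77963\ldots$, due to A. Florian \cite{Flo05}.
He proved that the simplex bound of \cite{Bor78} in $S^3$ is a strictly decreasing function of
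the radius. This verifies the conjecture for radii at least $\frac{\pi}{10}$, and it also shows
that the simplex bound is too weak for every smaller radius. Bounds in $\R^3$ dispose of
sufficiently small radii by a limiting argument. Our main result is the full conjecture.

\begin{theo}
\label{main600}
The density of any packing of at least three equal balls in $S^3$ is at most
$$
\Delta_Q=\frac{60}{\pi}\left(\frac{\pi}5-\sin\frac{\pi}5\right)=0.77412\ldots.
$$
Equality holds if and only if the balls have radius $\frac{\pi}{10}$ and their centers are the
vertices of a regular $600$-cell.
\end{theo}

For radii below $\frac{\pi}{10}$, we replace the simplex bound by the exact minimum volume of a
Dirichlet-Voronoi cell. In $\R^3$, the corresponding statement is the dodecahedral theorem of
T.C. Hales and S. McLaughlin \cite{HaM10}.

\begin{theo}
\label{dodeca}
Let $0<\varphi\leq\frac{\pi}{10}$, and let $Z(\varphi)$ be a regular spherical dodecahedron of
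inradius $\varphi$. In any packing of balls of radius $\varphi$ in $S^3$, the volume of each
Dirichlet-Voronoi cell is at least that of $Z(\varphi)$, with equality only if the cell is
congruent to $Z(\varphi)$. For every such $\varphi$, equality occurs in some packing.
\end{theo}

In particular, a packing of radius $\varphi<\frac{\pi}{10}$ has at most $2\pi^2/|Z(\varphi)|$
balls, where $|Z(\varphi)|$ is the volume, and this improves on the simplex bound for all these
radii. In high dimensions, the densest packing is again determined by a simplicial regular
polytope.

\begin{theo}
\label{maincross}
Let $d\geq 300$. The density of any packing of at least $d$ equal balls in $S^{d-1}$ is at most
$2d\,\omega(\frac{\pi}4)$. Equality holds if and only if the balls have radius $\frac{\pi}4$
and their centers are the vertices of a regular crosspolytope.
\end{theo}

Some lower bound on $d$ is needed here. If $d=25$, then $2d\,\omega(\frac{\pi}4)<0.0015$, while
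small balls can be packed into $S^{24}$ with density close to the density $0.0019\ldots$ of the
Leech lattice. Finally, Theorem~A turns into a stability statement in which neither the number
nor the radius of the balls is given.

\begin{coro}
\label{stability}
Let $P$ be the $600$-cell and $k\geq 3$ if $d=4$, and let $P$ be the regular crosspolytope and
$k\geq d$ if $d\geq 300$. There exists $\varepsilon'_P>0$, depending only on $P$, such that if a
packing of $k$ equal balls in $S^{d-1}$ has density at least $(1-\varepsilon)\Delta_P$ where
$0\leq\varepsilon<\varepsilon'_P$, then $k=k_P$, and for some $\Phi\in O(d)$, each center is
within spherical distance $c_P\varepsilon$ of a vertex of $\Phi P$.
\end{coro}

We do not determine the densest packing for $5\leq d\leq 299$. We also leave open the companion
conjecture in \cite{FTL59} that the $600$-cell gives the thinnest covering of $S^3$.

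As for notation, $\langle x,y\rangle$ and $\|x\|$ are the Euclidean scalar product and norm,
$o$ is the origin, and $B^3$ is the unit ball of $\R^3$. The spherical volume of
$X\subset S^{d-1}$ is denoted by $|X|$. The Dirichlet-Voronoi cell of a center $x$ of a packing
consists of the points of the sphere that are at least as close to $x$ as to any other center.

The deepest tool that we use is an inequality of T.C. Hales about thirteen or more neighbors of
a ball in $\R^3$ (Theorem~\ref{hales} below). Its proof is computer assisted and has been
formally verified. Our own calculations can be checked by hand. The idea of moving the twelve
nearest faces of a cell inwards, and paying for the other faces by such an inequality, goes back
to the plan of L. Fejes T\'oth \cite{FTL64} for the Euclidean dodecahedral conjecture.
Hales \cite{Hal13} deduced the Euclidean statement, even for the surface area, from his
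inequality and further computer calculations. What makes the method work in $S^3$ is that under
radial projection of a cell, the feet of the perpendiculars to its faces form a Euclidean
packing with some room to spare, and this room makes up for the distortion of the volume.
For the crosspolytope, we combine a linear programming bound of V.I. Levenshtein \cite{Lev79}
with the reduction to a cap used by V.M. Sidelnikov \cite{Sid74} and by G.A. Kabatiansky and
V.I. Levenshtein \cite{KaL78}.

Section~\ref{secprep} collects the results quoted from the literature and two elementary
estimates. We describe the projected cell in Section~\ref{seccell}, estimate volumes in
Section~\ref{secvol}, and prove Theorem~\ref{dodeca} in Section~\ref{secdodeca}.
Theorem~\ref{main600} follows in Section~\ref{sec600}. After the linear programming bound in
Section~\ref{seclp}, we prove Theorem~\ref{maincross} in Section~\ref{seccross} and
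Corollary~\ref{stability} in Section~\ref{secstab}.

\section{Preparatory statements}
\label{secprep}

Throughout the paper, we set
$$
R=1.26.
$$
The first statement is the case of twelve points of the moment theorem of L. Fejes T\'oth
(see \cite[Chapter~V]{FTL72} or \cite{FTL64}).

\begin{theo}[L. Fejes T\'oth]
\label{moment}
For any $\theta\in(0,\frac{\pi}2)$, the area of the union of twelve caps of radius $\theta$ on
$S^2$ is maximal when the centers are the vertices of a regular icosahedron.
\end{theo}

The next one is inequality $(L_{12})$ of \cite{Hal13}, rescaled by the factor $\frac12$. It is
proved in \cite{Hal12}, and it is formally verified in \cite{Hal17} under the name local annulus
inequality.

\begin{theo}[Hales]
\label{hales}
If $p_1,\ldots,p_m\in\R^3$ satisfy $1\leq\|p_i\|\leq R$ for all $i$, and $\|p_i-p_j\|\geq 1$
for $i\neq j$, then
$$
\sum_{i=1}^m(R-\|p_i\|)\leq 12(R-1).
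$$
\end{theo}

Large balls are handled by the simplex bound of \cite{Bor78} and by the results of \cite{Ran55}.

\begin{theo}[K. B\"or\"oczky]
\label{simplexbound}
For $\varphi\in(0,\frac{\pi}4)$, let $V$ be the volume of the regular tetrahedron of edge length
$2\varphi$ in $S^3$, and let $W$ be the total volume of the four sectors that it cuts out of the
balls of radius $\varphi$ around its vertices. Then the density of any packing of balls of
radius $\varphi$ in $S^3$ is at most $W/V$.
\end{theo}

\begin{theo}[Rankin]
\label{rankin}
If $k\geq 2$ balls of radius $\varphi$ form a packing in $S^{d-1}$, then
$\cos2\varphi\geq\frac{-1}{k-1}$. In addition, $k\leq d+1$ if $\varphi>\frac{\pi}4$, and
$k\leq 2d$ if $\varphi=\frac{\pi}4$.
\end{theo}

We close the section with two elementary estimates.

\begin{lemma}
\label{polynomial}
If $1\leq h\leq R$, then $(2-h^2)^2>1.03\,(R-h)(2R+h)$.
\end{lemma}
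\proof Let $h=1+x$. The left hand side is $1-4x+2x^2+4x^3+x^4$, and the right hand side is
$0.942656-3.3578x-1.03x^2$. As $x\geq 0$, their difference is at least $0.05-0.7x+3x^2$.
This quadratic is positive because $0.7^2<4\cdot 3\cdot 0.05$. \proofbox

\begin{lemma}
\label{capvolume}
Let $d\geq 3$, $\varphi\in(0,\frac{\pi}2)$ and $s=\cos2\varphi$. Then
\begin{description}
\item{(i)} $\omega(\varphi)\geq(2\pi d)^{-1/2}\sin^{d-1}\varphi$;
\item{(ii)} $\omega(\varphi)\leq(1-s)^{\frac{d-1}2}\,\omega(\frac{\pi}4)$ if $s\geq 0$;
\item{(iii)} $\omega(\varphi)\leq(1-s)^{\frac{d-1}2}(1+s)^{-\frac12}\,\omega(\frac{\pi}4)$
if $s<0$.
\end{description}
\end{lemma}
\proof Writing $\nu_d=\pi^{d/2}/\Gamma(\frac d2+1)$ for the volume of the unit ball of $\R^d$,
we have
$$
\omega(\varphi)=\frac{(d-1)\nu_{d-1}}{d\,\nu_d}\,\sin^{d-1}\varphi
\int_0^1\frac{t^{d-2}}{\sqrt{1-t^2\sin^2\varphi}}\,dt.
$$
The integral is at least $\frac1{d-1}$, and $\nu_{d-1}/\nu_d\geq\sqrt{d/(2\pi)}$ by the
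logarithmic convexity of $\Gamma$, which proves (i). Since $2\sin^2\varphi=1-s$ and the integral
increases with $\varphi$, we obtain (ii). If $s<0$, then $(1-t^2/2)/(1-t^2\sin^2\varphi)$
increases on $[0,1]$, and it equals $(1+s)^{-1}$ at $t=1$. This yields (iii). \proofbox

\section{The radial projection of a Dirichlet-Voronoi cell}
\label{seccell}

In Sections~\ref{seccell}--\ref{secdodeca}, we fix a packing of balls of radius
$\varphi\in(0,\frac{\pi}{10}]$ in $S^3$ and one of its centers $x_0$, whose Dirichlet-Voronoi
cell is denoted by $D$. We set
\begin{equation}
\label{udef}
\tau=\tan\varphi,\qquad u=\tau^2\leq\tan^2\frac{\pi}{10}=1-\frac2{\sqrt5}<0.11,\qquad
\kappa=1+\frac u3.
\end{equation}
We identify $x_0^\bot$ with $\R^3$. The map
$$
\Pi(y)=\frac{x_0+\tau y}{\sqrt{1+u\|y\|^2}}
$$
is a bijection from $\R^3$ onto the open hemisphere centered at $x_0$, and $\Pi(B^3)$ is the
ball of the packing around $x_0$. The usual formula for the Jacobian of the radial projection
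shows that any Borel set $X\subset\R^3$ satisfies
\begin{equation}
\label{measure}
|\Pi(X)|=\tau^3\mu_u(X),\quad\mbox{where }\ \mu_u(X)=\int_Xw_u(\|y\|)\,dy
\ \mbox{ and }\ w_u(r)=\frac1{(1+ur^2)^2}.
\end{equation}
Let $Z\subset\R^3$ be a regular dodecahedron circumscribed about $B^3$, so we may take
$Z(\varphi)=\Pi(Z)$. The circumradius of $Z$ is $\sqrt3\tan\frac{\pi}5=1.2584\ldots$, and hence
\begin{equation}
\label{ZinR}
Z\subset RB^3.
\end{equation}

Let $x_1,\ldots,x_n$ be the centers different from $\pm x_0$. We write
$x_i=x_0\cos2\theta_i+v_i\sin2\theta_i$ where $\varphi\leq\theta_i<\frac{\pi}2$ and $v_i$ is a
unit vector in $\R^3$, and we define
$$
h_i=\frac{\tan\theta_i}{\tau}\geq 1,\qquad p_i=h_iv_i,\qquad
K=\{y\in\R^3:\,\langle y,v_i\rangle\leq h_i\mbox{ for }i=1,\ldots,n\}.
$$

\begin{lemma}
\label{projection}
The part of $D$ in the open hemisphere centered at $x_0$ is $\Pi(K)$, and
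$$
\|p_i-p_j\|^2\geq 1+u\quad\mbox{for $i\neq j$.}
$$
\end{lemma}
\proof The inequality $\langle\Pi(y),x_i\rangle\leq\langle\Pi(y),x_0\rangle$ reads
$\tau\langle y,v_i\rangle\sin2\theta_i\leq 1-\cos2\theta_i$, that is,
$\langle y,v_i\rangle\leq h_i$. A center at $-x_0$ imposes no condition in the open hemisphere.
This proves the first statement. Next, we have
$x_i=\big((1-uh_i^2)x_0+2\tau p_i\big)/(1+uh_i^2)$, therefore
\begin{equation}
\label{chordal}
\|x_i-x_j\|^2=\frac{4u\,\|p_i-p_j\|^2}{(1+uh_i^2)(1+uh_j^2)}.
\end{equation}
The packing condition says that the left hand side is at least $4\sin^2\varphi=\frac{4u}{1+u}$.
The second statement now follows from $h_i,h_j\geq 1$. \proofbox

Our next aim is to find a large disc in each face of $K$ that is near to $o$. If $h_i\leq R$,
then let
$$
F_i=\{p_i+z:\,\langle z,v_i\rangle=0\mbox{ and }\|z\|\leq\kappa\,\varrho(h_i)\},
\quad\mbox{where }\ \varrho(h)=\frac{2-h^2}{\sqrt{4-h^2}}.
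$$
The factor $\kappa$ is what we gain from the term $u$ in Lemma~\ref{projection}.

\begin{lemma}
\label{disc}
If $h_i\leq R$, then $F_i\subset K$.
\end{lemma}
\proof We set $h=h_i$ and $\lambda=\sqrt{1+u}$, and note that $1\leq h^2<2$. Fix $j\neq i$.
Let $\ell=\|p_j-p_i\|\geq\lambda$, and let $\gamma$ be the angle of the vectors $p_j$ and
$p_j-p_i$. Then
$$
h^2=h_j^2+\ell^2-2h_j\ell\cos\gamma\geq 2h_j\ell(1-\cos\gamma)\geq 2\lambda(1-\cos\gamma).
$$
Thus $\cos\gamma\geq 1-\frac{h^2}{2\lambda}>0$, and hence
$$
\tan\gamma\leq\frac h{\varrho_*},\quad\mbox{where }\
\varrho_*=\frac{2\lambda-h^2}{\sqrt{4\lambda-h^2}}.
$$
We have $h_j-\langle p_i,v_j\rangle=\ell\cos\gamma$. If $\beta$ is the angle of $v_i$ and $v_j$,
then $h\sin\beta=\ell\sin\gamma$, both sides being the distance of $p_i$ from the line $\R v_j$.
It follows that if $\langle z,v_i\rangle=0$ and $\|z\|\leq\varrho_*$, then
$$
h_j-\langle p_i+z,v_j\rangle\geq\ell\cos\gamma-\|z\|\sin\beta
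=\ell\cos\gamma\left(1-\frac{\|z\|\tan\gamma}h\right)\geq 0.
$$

It remains to check that $\varrho_*\geq\kappa\,\varrho(h)$. As $1\leq h^2<2$, we have
$$
\frac{2\lambda-h^2}{2-h^2}=1+\frac{2(\lambda-1)}{2-h^2}\geq 2\lambda-1\geq
1+\frac{4(\lambda-1)}{4-h^2}=\frac{4\lambda-h^2}{4-h^2}.
$$
Therefore $\varrho_*^2/\varrho(h)^2\geq 2\lambda-1\geq 1+u-\frac{u^2}4\geq\kappa^2$, where the
last step uses (\ref{udef}). \proofbox

\section{Volume estimates related to the dodecahedral bound}
\label{secvol}

We start with polyhedra bounded by twelve planes touching $B^3$.

\begin{lemma}
\label{twelve}
If $e_1,\ldots,e_{12}\in S^2$ and
$K'=\{y\in\R^3:\,\langle y,e_i\rangle\leq 1\mbox{ for }i=1,\ldots,12\}$, then
$$
\mu_u(K'\cap RB^3)\geq\mu_u(Z).
$$
In the case of equality, $K'=\Phi Z$ for some $\Phi\in O(3)$.
\end{lemma}
\proof Let $A(r)$ be the area of $\{v\in S^2:\,rv\in K'\}$, and define $A_Z(r)$ in the same way
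for $Z$. Both functions are continuous. Polar coordinates and (\ref{ZinR}) give
$$
\mu_u(K'\cap RB^3)-\mu_u(Z)=\int_1^Rr^2w_u(r)\big(A(r)-A_Z(r)\big)\,dr.
$$
For $r>1$, the number $4\pi-A(r)$ is the area of the union of the caps of radius
$\arccos\frac1r$ around $e_1,\ldots,e_{12}$. The exterior unit normals of $Z$ are the vertices of
a regular icosahedron $I$, so $A(r)\geq A_Z(r)$ by Theorem~\ref{moment}.

In the case of equality, we have $A=A_Z$ on $[1,R]$. We use this at
$r=1/\cos\varphi_I=1.175\ldots$, where the twelve caps belonging to $Z$ do not overlap. We find
that the caps of radius $\varphi_I$ around $e_1,\ldots,e_{12}$ do not overlap either. According
to Theorem~A with $\varepsilon=0$, their centers are the vertices of a regular icosahedron.
\proofbox

If $h_i\leq R$, then we consider the truncated cone and the segment of $RB^3$ defined by
\begin{eqnarray*}
T_i&=&\{tz:\,z\in F_i\mbox{ and }h_i^{-1}<t\leq 1\},\\
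C_i&=&\{y\in RB^3:\,\langle y,v_i\rangle>h_i\}.
\end{eqnarray*}
Lemma~\ref{disc} and $o\in K$ yield that $T_i\subset K$, and every $y\in T_i$ satisfies
$\langle y,v_i\rangle>1$. The sets $T_i$ do not overlap, since they lie in the cones with apex
$o$ over different faces of $K$.

\begin{lemma}
\label{gainloss}
Let $1\leq H\leq R$.
\begin{description}
\item{(i)} If $h_i\leq H$, then
$\displaystyle\mu_u(T_i)\geq\frac{\pi}{3.09}\,w_u(H)\,(2-H^2)^2\,(h_i-1)$.
\item{(ii)} If $H\leq h_i\leq R$, then
$\displaystyle\mu_u(C_i)\leq\frac{\pi}3\,w_u(H)\,(R-H)(2R+H)\,(R-h_i)$.
\end{description}
\end{lemma}
\proof Let $h=h_i$. Using $h^2+h+1\geq 3h$ and $h(4-h^2)\leq\frac{16}{3\sqrt3}<3.09$, we see that
the Euclidean volume of $T_i$ is
$$
\frac{\pi}3\,\kappa^2\varrho(h)^2\,\frac{h^3-1}{h^2}\geq
\pi\kappa^2\,\frac{(2-h^2)^2}{h(4-h^2)}\,(h-1)\geq\frac{\pi\kappa^2}{3.09}\,(2-h^2)^2(h-1).
$$
We have $\varrho(h)^2\leq\frac13$ and $\kappa^2\leq 1+u\leq 1+uh^2$. Hence any $y\in T_i$
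satisfies
$$
1+u\|y\|^2\leq 1+uh^2+\frac u3\,\kappa^2\leq\kappa\,(1+uh^2),
$$
or in other words, $w_u(\|y\|)\geq w_u(h)/\kappa^2$. The factors $\kappa^2$ cancel, and (i)
follows because $w_u(h)(2-h^2)^2$ decreases on $[1,R]$.

The Euclidean volume of $C_i$ is $\frac{\pi}3(R-h)^2(2R+h)$, and $w_u(\|y\|)\leq w_u(h)$ for
$y\in C_i$. Since both $w_u(h)$ and $(R-h)(2R+h)$ decrease on $[1,R]$, we conclude (ii).
\proofbox

The last estimate of the section compares different radii.

\begin{lemma}
\label{monotone}
The density $\Delta_Z(\varphi)$ of the inscribed ball in $Z(\varphi)$ is strictly increasing on
$(0,\frac{\pi}{10}]$, and $\Delta_Z(\frac{\pi}{10})=\Delta_Q$.
\end{lemma}
\proof By (\ref{measure}), we have $1/\Delta_Z(\varphi)=1+\mu_u(Z\backslash B^3)/\mu_u(B^3)$ for
$u=\tan^2\varphi$. If $u<u'$, then
$$
\frac{w_u(r)}{w_{u'}(r)}=\left(\frac{1+u'r^2}{1+ur^2}\right)^2
$$
is strictly increasing for $r\geq 0$. Writing $q$ for its value at $r=1$, we get
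$\mu_u(B^3)<q\,\mu_{u'}(B^3)$ and $\mu_u(Z\backslash B^3)>q\,\mu_{u'}(Z\backslash B^3)$, which
proves the monotonicity. The Dirichlet-Voronoi cells of the vertices of the $600$-cell are the
radial projections of the facets of the dual $120$-cell. They are congruent to
$Z(\frac{\pi}{10})$, and this gives the second statement. \proofbox

\section{The proof of Theorem~\ref{dodeca}}
\label{secdodeca}

According to (\ref{measure}) and Lemma~\ref{projection}, we have $|D|\geq\tau^3\mu_u(K)$ and
$|Z(\varphi)|=\tau^3\mu_u(Z)$. Thus our task is to compare $\mu_u(K)$ with $\mu_u(Z)$. We may
assume that $h_1\leq\ldots\leq h_n$, and we write $m$ for the number of indices with $h_i<R$.\\

\noindent{\bf Case 1 } $m\leq 12$

We take $e_i=v_i$ for $i\leq m$, choose the remaining $e_i\in S^2$ arbitrarily, and define $K'$
as in Lemma~\ref{twelve}. If $y\in K'\cap RB^3$, then $\langle y,v_i\rangle\leq 1\leq h_i$ for
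$i\leq m$, and $\langle y,v_i\rangle\leq R\leq h_i$ for $i>m$. Hence $K'\cap RB^3\subset K$, and
Lemma~\ref{twelve} yields $\mu_u(K)\geq\mu_u(Z)$.

If equality holds, then $K'=\Phi Z$ for some $\Phi\in O(3)$, and $\Phi Z\subset K$ by
(\ref{ZinR}). As the convex set $K$ has the same measure as $\Phi Z$, we deduce that
$K=\Phi Z$.\\

\noindent{\bf Case 2 } $m\geq 13$

We define $K'$ by $e_i=v_i$ for $i=1,\ldots,12$. Then $K$ contains
$(K'\cap RB^3)\backslash(C_{13}\cup\ldots\cup C_m)$. It also contains the non-overlapping sets
$T_1,\ldots,T_{12}$, which are disjoint from $K'$. It follows from Lemma~\ref{twelve} that
\begin{equation}
\label{balance}
\mu_u(K)-\mu_u(Z)\geq\sum_{i=1}^{12}\mu_u(T_i)-\sum_{i=13}^m\mu_u(C_i).
\end{equation}
By Lemma~\ref{projection}, we may apply Theorem~\ref{hales} to $p_1,\ldots,p_m$. After
rearranging, it says that
$$
\sum_{i=1}^{12}(h_i-1)\geq\sigma,\quad\mbox{where }\ \sigma=\sum_{i=13}^m(R-h_i)>0.
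$$
Now (\ref{balance}), Lemma~\ref{gainloss} with $H=h_{13}$ and Lemma~\ref{polynomial} lead to
$$
\mu_u(K)-\mu_u(Z)\geq\frac{\pi\,w_u(H)\,\sigma}{3.09}
\Big((2-H^2)^2-1.03\,(R-H)(2R+H)\Big)>0.
$$

\medskip

The two cases together prove that $|D|\geq|Z(\varphi)|$. If equality holds, then we are in
Case~1, and $K=\Phi Z$ is bounded. Since $D$ is star-shaped with respect to $x_0$, it then lies
in the open hemisphere centered at $x_0$, and $D=\Pi(\Phi Z)$ is congruent to $Z(\varphi)$.

Finally, let $v_1,\ldots,v_{12}$ be the exterior unit normals of $Z$, and let
$x_i=x_0\cos2\varphi+v_i\sin2\varphi$. For $i\neq j$, we have
$\|v_i-v_j\|^2\geq 2-\frac2{\sqrt5}\geq 1+u$ by (\ref{udef}). Thus (\ref{chordal}) shows that the
balls of radius $\varphi$ around $x_0,\ldots,x_{12}$ form a packing, and the cell of $x_0$ in
this packing is $Z(\varphi)$. \proofbox

\section{The case of the $600$-cell}
\label{sec600}

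We recall that $|S^3|=2\pi^2$, and a ball of radius $\varphi$ in $S^3$ has volume
$\pi(2\varphi-\sin2\varphi)$. The next lemma is contained in Florian's monotonicity theorem
\cite{Flo05}. We give a short direct proof of the part that we need.

\begin{lemma}
\label{large}
The functions $V(\varphi)$ and $W(\varphi)$ of Theorem~\ref{simplexbound}, extended continuously
to $\varphi=\frac{\pi}4$, satisfy $W(\varphi)/V(\varphi)<\Delta_Q$ for
$\frac{\pi}{10}<\varphi\leq\frac{\pi}4$.
\end{lemma}
\proof Let $\frac{\pi}{10}\leq\varphi\leq\frac{\pi}4$. We set again $\tau=\tan\varphi$ and
$u=\tau^2$, so now $0.1<u\leq 1$. By the Spherical Law of Cosines, the angle $\beta$ of a face
and the dihedral angle $\alpha$ of the tetrahedron satisfy
$$
\cos\beta=\frac{\cos2\varphi}{1+\cos2\varphi}=\frac{1-u}2,\qquad
\cos\alpha=\frac{\cos\beta}{1+\cos\beta}=\frac{1-u}{3-u}.
$$
In particular, $\frac{2\pi}5\leq\alpha\leq\frac{\pi}2$, and differentiation with respect to
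$\varphi$ gives
$$
\alpha'=\frac{2\tau(1+u)}{(3-u)\sqrt{2-u}}=\frac{2\tau(1-2\cos\alpha)}{\sqrt{2-u}}>0.
$$
The solid angle at a vertex is $3\alpha-\pi$, thus $W=(3\alpha-\pi)(2\varphi-\sin2\varphi)$.
The Schl\"afli formula yields $V'=6\varphi\,\alpha'$. Using $2-2\cos2\varphi=2\tau\sin2\varphi$,
we obtain
\begin{equation}
\label{WV}
1-\frac{W'}{V'}=\frac{\sin2\varphi}{2\varphi}
\left(1-\frac{\alpha-\frac{\pi}3}{1-2\cos\alpha}\,\sqrt{2-u}\right).
\end{equation}

The function $1-2\cos\alpha$ is convex on $[\frac{\pi}3,\frac{\pi}2]$ and vanishes at
$\frac{\pi}3$. Hence the fraction inside the brackets is at most its value at
$\alpha=\frac{2\pi}5$, which is less than $0.5484$. Since $\sqrt{2-u}\leq\sqrt2\,(1-\frac u4)$
and $0.5484\sqrt2<0.776$, the bracket in (\ref{WV}) is at least $0.224+0.194u$.

Next, $\varphi\leq\frac23\tan\varphi+\frac13\sin\varphi\cos\varphi$ because the derivative of
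the right hand side is $\frac23(\cos^{-2}\varphi+\cos^2\varphi)-\frac13\geq 1$. This inequality
is equivalent to $\frac{\sin2\varphi}{2\varphi}\geq(1+\frac23u)^{-1}$. We deduce from (\ref{WV})
and $u>0.1$ that
$$
1-\frac{W'}{V'}\geq\frac{0.224+0.194u}{1+\frac23u}>0.226>1-\Delta_Q.
$$
Therefore $\Delta_QV-W$ is strictly increasing. It vanishes at $\varphi=\frac{\pi}{10}$, where
$V=\frac{2\pi^2}{600}$ and $3\alpha-\pi=\frac{\pi}5$. \proofbox

\noindent{\bf Proof of Theorem~\ref{main600} } Consider a packing of $k\geq 3$ balls of radius
$\varphi$ in $S^3$, and let $\Delta=k(2\varphi-\sin2\varphi)/(2\pi)$ be its density.

If $\varphi\leq\frac{\pi}{10}$, then $k\,|Z(\varphi)|\leq|S^3|$ by Theorem~\ref{dodeca}, as the
Dirichlet-Voronoi cells tile $S^3$. Thus $\Delta\leq\Delta_Z(\varphi)\leq\Delta_Q$ by
Lemma~\ref{monotone}, and the last inequality is strict unless $\varphi=\frac{\pi}{10}$.

If $\frac{\pi}{10}<\varphi<\frac{\pi}4$, then $\Delta\leq W(\varphi)/V(\varphi)<\Delta_Q$ by
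Theorem~\ref{simplexbound} and Lemma~\ref{large}.

If $\varphi\geq\frac{\pi}4$, then we use Theorem~\ref{rankin}. For $k=3,4,5$, the estimate
$2\varphi\leq\arccos\frac{-1}{k-1}$ shows that $\Delta$ is less than $0.587$, $0.617$ and
$0.681$, respectively. For $k\geq 6$, we have $\varphi=\frac{\pi}4$ and $k\leq 8$, so
$\Delta<0.727$.

In summary, $\Delta\leq\Delta_Q$, and equality forces $\varphi=\frac{\pi}{10}$ and hence $k=120$.
In this case, the centers are the vertices of a regular $600$-cell by Theorem~A. \proofbox

\section{The linear programming bound of degree three}
\label{seclp}

The first Gegenbauer polynomials associated to $S^{d-1}$ are
$$
G_0=1,\qquad G_1=t,\qquad G_2=\frac{dt^2-1}{d-1},\qquad G_3=\frac{(d+2)t^3-3t}{d-1}.
$$
Let $f=a_0G_0+\ldots+a_3G_3$ where $a_0>0$ and $a_1,a_2,a_3\geq 0$, and suppose that $f\leq 0$ on
$[-1,s]$. The linear programming bound (see \cite{DGS77} or \cite{KaL78}) says that a subset of
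$S^{d-1}$ in which different points have scalar product at most $s$ has at most $f(1)/a_0$
elements. The next lemma is Levenshtein's bound of degree three \cite{Lev79}, written in terms of
$$
g(s)=\frac{\left(1+\frac{d+1}2\,s\right)(1-s)^{\frac{d+1}2}}{1-ds^2},\qquad
0\leq s<\frac1{\sqrt d}.
$$

\begin{lemma}
\label{cubic}
Let $d\geq 3$ and $0\leq s<1/\sqrt d$. If $k$ points of $S^{d-1}$ have pairwise scalar products
at most $s$, then $k(1-s)^{\frac{d-1}2}\leq 2d\,g(s)$.
\end{lemma}
\proof Let $b=\frac{1+s}{1+ds}$, which is larger than $s$, and let $f(t)=(t-s)(t+b)^2$. The
coefficients
$$
a_3=\frac{d-1}{d+2},\qquad a_2=\frac{(d-1)(2b-s)}d,\qquad a_1=\frac3{d+2}-s^2+(b-s)^2,
$$
$$
a_0=\frac{2b-s}d-sb^2=\frac{(2+(d+1)s)(1-ds^2)}{d(1+ds)^2}
$$
are all positive, and $f(1)=(1-s)(2+(d+1)s)^2/(1+ds)^2$. Therefore
$$
k\leq\frac{d\,(2+(d+1)s)(1-s)}{1-ds^2},
$$
which is the statement. \proofbox

\begin{lemma}
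\label{gestimate}
If $d\geq 300$ and $s_0=0.9/\sqrt d$, then
\begin{description}
\item{(i)} $g(0)=1$, and $g(s)<1$ for $0<s\leq s_0$;
\item{(ii)} $\sqrt{2\pi d}\;g(s_0)<0.9$.
\end{description}
\end{lemma}
\proof For $0<s\leq s_0$ and $y=\frac{d+1}2\,s$, we have
$$
g(s)\leq\frac{(1+y)e^{-y}}{1-ds^2},\qquad 1-ds^2\geq 0.19,\qquad ds^2\leq\frac{4y^2}d.
$$
The function $(1+y)e^{-y}$ is decreasing. If $y\geq 4$, then it is at most $5e^{-4}<0.19$.
If $0<y\leq 4$, then $e^y\geq 1+y+\frac{y^2}2$ yields
$$
(1+y)e^{-y}\leq 1-\frac{y^2}{2+2y+y^2}\leq 1-\frac{y^2}{26}<1-\frac{4y^2}d\leq 1-ds^2.
$$
This proves (i). If $s=s_0$, then $y\geq y_0$ for $y_0=0.45\sqrt d>7.79$. As $y(1+y)e^{-y}$
decreases for $y\geq 2$, we conclude that
$$
\sqrt{2\pi d}\;g(s_0)\leq\frac{\sqrt{2\pi}}{0.45\cdot 0.19}\,y_0(1+y_0)e^{-y_0}
<30\cdot 7.79\cdot 8.79\cdot e^{-7.79}<0.9.
$$
\proofbox

\section{The case of Crosspolytopes}
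\label{seccross}

\noindent{\bf Proof of Theorem~\ref{maincross} } Let $P$ be the regular crosspolytope, so
$\Delta_P=2d\,\omega(\frac{\pi}4)$. Consider a packing of $k\geq d$ balls of radius $\varphi$ and
density $\Delta$ in $S^{d-1}$. We set $s=\cos2\varphi$ and $s_0=0.9/\sqrt d$.\\

\noindent{\bf Case 1 } $s<0$

Theorem~\ref{rankin} gives $k\leq d+1$ and $s\geq\frac{-1}{d-1}$. By Lemma~\ref{capvolume}~(iii),
$$
\frac{\Delta}{\Delta_P}\leq\frac{d+1}{2d}\,\sqrt e\,\sqrt{\frac{d-1}{d-2}}<0.9.
$$

\noindent{\bf Case 2 } $0\leq s\leq s_0$

Lemma~\ref{capvolume}~(ii) and Lemma~\ref{cubic} yield $\Delta/\Delta_P\leq g(s)$. According to
Lemma~\ref{gestimate}~(i), this bound is $1$ for $s=0$, and it is less than $1$ otherwise.\\

\noindent{\bf Case 3 } $s>s_0$

Let $r=\sqrt{(1-s)/(1-s_0)}\in(0,1)$. By averaging and Lemma~\ref{capvolume}~(i), some spherical
ball of radius $\arcsin r$ contains $k'\geq k\,r^{d-1}/\sqrt{2\pi d}$ of the centers. In suitable
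coordinates, these centers have the form $(z,\sqrt{1-\|z\|^2})$ where $z\in\R^{d-1}$ and
$\|z\|\leq r$. We replace each of them by
$$
r^{-1}\left(z,\sqrt{r^2-\|z\|^2}\right)\in S^{d-1}.
$$
Since $|\sqrt{r^2-a}-\sqrt{r^2-a'}|\geq|\sqrt{1-a}-\sqrt{1-a'}|$ for $a,a'\in[0,r^2]$, the squared
distances between the new points are at least $2(1-s)/r^2=2(1-s_0)$. Thus their scalar products
are at most $s_0$, and Lemma~\ref{cubic} gives
$$
k(1-s)^{\frac{d-1}2}=k\,r^{d-1}(1-s_0)^{\frac{d-1}2}
\leq\sqrt{2\pi d}\;k'(1-s_0)^{\frac{d-1}2}\leq 2d\,\sqrt{2\pi d}\;g(s_0).
$$
It follows from Lemma~\ref{capvolume}~(ii) and Lemma~\ref{gestimate}~(ii) that
$\Delta/\Delta_P<0.9$.\\

We have shown that $\Delta\leq\Delta_P$, and that equality forces $s=0$, and hence $k=2d$. In
this case, the centers are the vertices of a regular crosspolytope by Theorem~A. \proofbox

\section{The proof of Corollary~\ref{stability}}
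\label{secstab}

We first claim that for any $\eta>0$, the densities of the packings in question whose radius
satisfies $|\varphi-\varphi_P|\geq\eta$ stay below a number that is less than $\Delta_P$.

For the $600$-cell, Section~\ref{sec600} bounds the density by $\Delta_Z(\varphi)$ if
$\varphi\leq\frac{\pi}{10}$, by $W(\varphi)/V(\varphi)$ if $\frac{\pi}{10}<\varphi<\frac{\pi}4$,
and by $0.727$ otherwise. The first function increases strictly to $\Delta_Q$. The second one is
continuous and less than $\Delta_Q$ on $(\frac{\pi}{10},\frac{\pi}4]$. For the crosspolytope,
Section~\ref{seccross} bounds the density by $g(s)\Delta_P$ if $0\leq s\leq s_0$, and by
$0.9\,\Delta_P$ otherwise. Here $g$ is continuous and less than $1$ on $(0,s_0]$. The claim
follows in both cases.

Consequently, if the densities $\Delta$ of a sequence of such packings tend to $\Delta_P$, then
their radii $\varphi$ tend to $\varphi_P$, and the integers $k=\Delta/\omega(\varphi)$ tend to
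$k_P$. Thus there is a positive $\varepsilon'_P\leq\min\{\varepsilon_P,1\}$ such that
$\Delta\geq(1-\varepsilon)\Delta_P$ and $0\leq\varepsilon<\varepsilon'_P$ imply $k=k_P$.

Since $\omega$ is convex on $[0,\frac{\pi}2]$ and $\omega(0)=0$, we then have
$$
\omega(\varphi)\geq(1-\varepsilon)\,\omega(\varphi_P)\geq\omega\big((1-\varepsilon)\varphi_P\big).
$$
Therefore $\varphi\geq(1-\varepsilon)\varphi_P\geq\varphi_P-\varepsilon$, and Theorem~A provides
the required $\Phi\in O(d)$. \proofbox

\end{document}
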